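# Homotopy height of a planar disc in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The homotopy height of a plane graph is the least $K$ such that a curve of length at most $K$ can sweep it from one boundary path to the other. Its complexity has been open since 2009, and it was conjectured to be NP-hard. We compute it exactly in polynomial time for unit or polynomially bounded weights, and give an FPTAS for arbitrary weights. As consequences, minimum-height drawings of connected plane graphs and the grid-major height of 3-connected planar graphs can be found in polynomial time.

## 1. Introduction

Blažej et al. [1] solve Ordered Level Planarity by sweeping a graph with a curve and enumerating the positions of that curve. The number of levels appears in the exponent, and they prove the problem XNLP-complete in this parameter. We address the more basic sweeping question: if only the embedding is prescribed, how short can the curve be kept?

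Let $G$ be a plane graph with positive integer edge weights whose outer face is bounded by two $s$–$t$ paths $X_0,X_1$. A *homotopy* is a sequence of $s$–$t$ walks from $X_0$ to $X_1$. Each step does one of two things:

- it inserts or deletes a spike $ee^{-1}$;
- it flips a bounded face, replacing a possibly trivial part of its boundary by the complementary part.

The *height* of a homotopy is the weight of its heaviest walk. The *homotopy height* is the minimum height.

**Previous results.** The problem was introduced by Chambers and Letscher [6] and by Brightwell and Winkler [4].

- Har-Peled, Nayyeri, Salavatipour and Sidiropoulos [12] gave an $O(\log n)$-approximation. Improving it was their main open problem.
- Optimal homotopies can be chosen monotone [5]. Using this, Chambers, de Mesmay and Ophelders [7] proved membership in NP. The best exact algorithm was exponential.
- Biedl et al. [2] identified a variant with *grid-major height*, the least number of rows of a grid containing the graph as a minor. They proved fixed-parameter tractability and recorded the conjecture that homotopy height is NP-hard.
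- Ophelders and Parsa [15] gave a polynomial algorithm for unit weights when the dual graph is a tree.

The general problem was still listed as open in 2025 [3].

**Theorem 1.** *Given $G$ and $K$, one can decide whether the homotopy height is at most $K$ in time polynomial in $K$ and the input size. If it is, one can construct a homotopy of height at most $K$ that flips every face exactly once. In particular, homotopy height is computable in polynomial time for unit or polynomially bounded weights.*

**Corollary 2.** *Homotopy height with arbitrary weights has an FPTAS. Moreover, the following are computable in polynomial time:*

1. *a drawing of a connected plane graph that minimizes the largest number of its points on a vertical line (previously known for trees [15]);*
2. *the grid-major height of a 3-connected planar graph (asked for triangulations in [2]);*
3. *the minimum rope length needed to sweep a pseudoline arrangement (asked in [3]).*

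We do not treat the version of [7] for closed curves on an annulus. Exact computation for binary weights also remains open, as does the minimum height of straight-line drawings. We have not optimized the polynomial.

**Method.** A *lens* is a local rule that replaces a subcurve by a shorter one, at a known temporary increase in length. We generate lenses by gluing overlapping ones, in the spirit of Knuth–Bendix completion [14]. Section 4 shows that any curve that can be shortened within a budget can be shortened by a single lens. Sections 5 and 6 show that planarity allows us to keep only polynomially many lenses. A greedy procedure then solves the problem.

## 2. The model

We use the dual, or cross-metric, picture [7, 10]. Let $D$ be a closed disc. Let $H$ be a graph drawn in $D$, with a set $V$ of $n\ge1$ interior vertices and $m$ edges of positive integer weights $w(e)$. Edges may end on $\partial D$, and every component of $H$ reaches $\partial D$. For Theorem 1, $V$ is the set of bounded faces of $G$, and $X_0,X_1$ are the two boundary arcs between $s$ and $t$.

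**Conventions.** Paths are piecewise linear, cross edges transversally, and have their ends off $H$. They avoid $V$, except for the flips defined below. A *curve* is a simple path. Boundaries of discs likewise avoid $V$ and cross edges transversally.

The *cells* of a disc $\Omega$ are the components of $\Omega\setminus H$. Its *segments* are the components of $\Omega\cap(H\setminus V)$. A *strand* of a path in $\Omega$ is a maximal subpath inside $\Omega$. A *band* is a disc with two boundary points, its *corners*, which split its boundary into two *sides*.

A *copy* of an object is its image under an isotopy preserving $H$ and $V$. We freely put objects in general position, push curves slightly off boundaries, and slide corners along crossing-free arcs. None of this changes lengths.

**Lengths.** Give edge $e$ the length $n\,w(e)+\varepsilon_e$, where the $\varepsilon_e$ are independent formal infinitesimals. Thus values lie in $\mathbb Z\times\mathbb Z^m$, ordered lexicographically. Write $[x]$ for the first coordinate of $x$, its *integer part*. The length $\|X\|$ of a path is the sum of the lengths of the edges it crosses, with multiplicity. Put $|X|=[\|X\|]$.

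**Flips and routes.** Number the vertices $0,\dots,n-1$. A *flip at $g$* is a path $Z$ passing once through $g\in V$ and through no other vertex. It splits the edge ends at $g$ into two groups, of total weights $a$ and $b$. Define
$$\operatorname{cost}(Z)=\|Z\|+n\max(a,b)+(\text{number of }g).$$
The integer part of a cost, taken modulo $n$, therefore identifies the vertex.

A flip can be pushed off its vertex in two ways. A *route* in $\Omega$ is a finite sequence of steps, each either a homotopy in $\Omega\setminus V$ with fixed ends or a passage between the two push-offs of a flip. Its cost is the largest cost of its flips, or $-\infty$ if it has none.

Paths correspond to walks in $G$. Two homotopic walks can be joined by first deleting and then inserting spikes. Assume that $K$ is at least the weights of $X_0$ and $X_1$, and put
$$N=nK+n-1.$$
Then the homotopy height is at most $K$ exactly when some route from $X_0$ to $X_1$ has cost with integer part at most $N$.

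**Lemma 3.** *(a) If a band contains a vertex, its sides have different lengths. (b) Two shortest paths with the same ends in a disc cross the same segments in the same order.*

*Proof.* (a) Every component of $H$ reaches $\partial D$, so some edge has exactly one end in the band. It crosses the two sides an odd number of times in total.

(b) Otherwise the plane graph of cells and segments contains two internally disjoint paths of equal length with common ends. They form a simple closed curve crossing some segment exactly once. This curve encloses an end of that segment, which must be a vertex. This contradicts (a). ∎

**Peeling.** Let $M$ be a band with sides $A,B$, where $B$ is shortest in $M$. Suppose that a curve $\beta\subset M$ with both ends on $B$ is also shortest. By Lemma 3, it runs parallel to the subarc of $B$ between its ends. We may then replace $M$ by a smaller copy, with the same side $A$, by moving that subarc just past $\beta$. We call this *peeling* $\beta$.

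The next lemma is the isotopy theorem of Chambers and Liokumovich [8] in our model. We phrase their parity argument using the Kauffman bracket [13].

**Lemma 4.** *If two curves between boundary points of $\Omega$ are joined in $\Omega$ by a route of cost at most $\theta$, they are joined by such a route whose flips are simple.*

*Proof.* Call two curves equivalent if a route of simple flips of cost at most $\theta$ joins them. For a generic path $X$, consider all ways of smoothing all its self-crossings. Let $\Phi(X)$ be the formal sum modulo 2 of the classes of those smoothings that have no closed component.

The sum $\Phi$ is invariant under Reidemeister moves in $\Omega\setminus V$. In the first move, the unwanted smoothing has a closed component. In the second, one unwanted smoothing has a closed component and the other two cancel. Invariance under the third follows from invariance under the second.

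Corresponding smoothings of the two push-offs of a flip differ by a simple flip of the same cost. Hence $\Phi$ is constant along the route. For a curve, $\Phi$ is just its class. ∎

## 3. Lenses

A *sweep* of a band consists of one simple flip at each of its vertices. These flips run from corner to corner inside the band and are otherwise pairwise disjoint. A sweep gives a route between the two sides. Its cost is the *height* of the sweep.

A *lens* $L$ is a band with a sweep, a *long side* $P$, a *short side* $Q$, and a *gate*, satisfying the following conditions.

- **(L1)** $\|Q\|<\|P\|$, and $Q$ is a shortest path in $L$.
- **(L2)** The gate is an arc in $L$ from an interior point of $Q$ to a point of $H$. It meets $H$ only at that end, and it avoids the sweep except possibly at a vertex. The side $P$ is shortest among paths in $L$ that avoid the gate.
- **(L3)** Either every component of $H\cap L$ contains a vertex, or $L$ is a *bigon*: $H\cap L$ is a single segment with both ends on $P$.

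The *slack* of $L$ is $\sigma(L)=\operatorname{height}(L)-\|P\|$. Bigons have slack $-\infty$.

If $P$ is a subpath of $X$, let $X[L]$ be the result of replacing it by $Q$. The sweep joins $X$ to $X[L]$ at cost $\|X\|+\sigma(L)$. We say that $L$ *fits* a curve $X$ if $L\cap X=P$.

A small disc around a vertex, with any two corners, is a lens. Its gate joins the shorter side to the vertex. We call these lenses *elementary*.

**Lemma 5 (climbing).** *Let $\beta$ be a path in a lens $L$ with both ends on one side $S$, and let $J$ be the subarc of $S$ between them. Suppose that $S=Q$ or that $\beta$ avoids the gate. Then a route in $L$ of cost at most $\|\beta\|+\sigma(L)$ joins $\beta$ to $J$. If $\beta$ and $J$ both avoid the gate, so does the route.*

*Proof.* If $\beta$ crosses the gate, slide each such crossing along the gate to $Q$. At no cost, this cuts $\beta$ into gate-avoiding pieces with ends on $Q$. We can treat them one at a time, since replacing a piece by an arc of $Q$ does not increase length. So assume that $\beta$ avoids the gate.

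The sweep cuts $L$ into a sequence of strips without interior vertices. If $J$ also avoids the gate, delete the gate from $L$, and ignore the flip at its end if that end is a vertex. In either case the strips are simply connected.

The path $\beta$ starts and ends in the strip next to $S$. Place two climbers at a point of $\beta$ in the farthest strip it visits, one heading for each end. By the mountain-climbing lemma [11], they can reach their ends, with backtracking, while always occupying the same strip. Indeed, in the graph of pairs of visits to a common strip, only the initial and final pairs have odd degree.

When the climbers are at $a,a'$, consider the path that follows $\beta$ to $a$, goes within the strip to $a'$, and follows $\beta$ to its end. Initially this is $\beta$. Finally it is homotopic to $J$.

Its homotopy class changes only when both climbers cross a flip $C$ whose vertex lies between them on $C$. The change is the flip obtained from $\beta$ by replacing $\beta[a,a']$ with $C[a,a']$. The opposite replacement turns $C$ into a gate-avoiding path between the corners, of length at least $\|P\|$. The new flip therefore costs at most $\|\beta\|+\operatorname{cost}(C)-\|P\|$. ∎

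Next we use retraction onto a shortest curve, as in [7, 9]. Let $M$ be a band with sides $A,B$, where $B$ is shortest in $M$. For a path $X$ avoiding $A$, with ends outside $M$, define its *collapse* $\rho(X)$ by replacing each strand in $M$ by the corresponding subarc of $B$.

**Lemma 6 (collapsing).**

*(a) Collapsing does not increase length. It decreases length unless every strand is shortest in $M$.*

*(b) It maps routes avoiding $A$ to routes. Flips at vertices of $M$ disappear, and every other flip is replaced by its collapse. The same holds for all routes in a disc that contains $M$ and has $A$ on its boundary.*

*(c) If $M$ is a lens with short side $B$, a route within $X\cup M$ of cost at most $\|X\|+\sigma(M)$ joins $X$ to $\rho(X)$.*

*Proof.* Part (a) is immediate. For (b), retract $M$ onto $B$ and extend by the identity. This map is continuous on the stated domains and induces $\rho$ up to homotopy. For (c), apply Lemma 5 to one strand at a time. ∎

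**Lemma 7 (separating bands).** *Let $M$ have sides $A,B$, and let $T$ have sides $Z,X$. Suppose that $B$ is shortest in $M$, that $X$ is shortest in $T$, and that $A\cap T=Z\cap M=\emptyset$. Then peeling makes $M$ disjoint from $T$. In particular, they share no vertex.*

*Proof.* Let $O$ be a component of $M\cap T$. Its boundary alternates between arcs of $B$ and arcs of $X$.

One of its $X$-arcs, $\beta$, separates $O$ from $A$ in $M$. The subarc $J$ of $B$ between the ends of $\beta$ contains all the $B$-arcs of $\partial O$. Likewise, one $B$-arc $\tau$ separates $O$ from $Z$ in $T$. The subarc $I$ of $X$ between its ends contains $\beta$. Hence
$$\|\tau\|\ge\|I\|\ge\|\beta\|\ge\|J\|\ge\|\tau\|.$$
So $\beta$ is shortest in $M$. Peeling it removes $O$ and reduces the number of crossings between $B$ and $X$. Repeat. ∎

Two lenses $L,M$, with long sides $P,A$, are *glued* if $W=P\cup A$ is a curve and $L\cap M=P\cap A$ is a subarc containing a crossing of $H$. Their union $U$ is a band with sides $W[L]$ and $W[M]$.

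**Lemma 8 (gluing).** *Let $L,M$ be glued, with $L$ not a bigon. Then $U$ satisfies (L3) and has a sweep of height*
$$\|W\|+\max(\sigma(L),\sigma(M)).$$
*A path between its corners has length at least $\|W[L]\|$ if it avoids the gate of $M$, and at least $\|W[M]\|$ if it avoids the gate of $L$. Consequently, $U$ is a lens whenever its shorter side is shortest in $U$.*

*Proof.* Extend each sweep alongside $W$, on its own side of $W$. This gives the claimed sweep and respects both gates. Condition (L3) is inherited. If $M$ is a bigon, its segment continues into $L$ at a common crossing.

In a path avoiding the gate of $M$, replace all strands in $M$ by subarcs of $A$. By (L2), this does not increase length. The result lies in $L\cup W$, so by (L1) its length is at least $\|W[L]\|$. The other bound is symmetric. The gate on the shorter side of $U$ therefore satisfies (L2). ∎

## 4. One lens suffices to shorten a curve

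Fix a disc $\Omega$ and two of its boundary points, the *poles*. The curves compared in this section run between the poles through the interior of $\Omega$.

The *threshold* $\theta(X)$ is the least cost of a route in $\Omega$ from $X$ to a curve that is no longer than $X$ and is not a copy of $X$. Here copies are taken within $\Omega$, with the poles fixed. The threshold is $+\infty$ if there is no such route.

Fix a value $\theta$ with $[\theta]\le N$. Write $X\approx Y$ if a route in $\Omega$ of cost less than $\theta$ joins them. Let $f$ be the vertex numbered $[\theta]\bmod n$. We repeatedly use the following fact:

> **(∗)** A flip of cost at most $\theta$ at a vertex other than $f$ has cost less than $\theta$, even in integer part.

A *bridge* is a pair $(L,X)$ in which the lens $L\subset\operatorname{int}\Omega$ fits $X$, and
$$\|X\|+\sigma(L)=\theta,\qquad X\not\approx X[L].$$
We call $X$ its *long curve*. The bridge *joins* the $\approx$-classes of $X$ and $X[L]$. The most expensive flip of $L$ is at $f$.

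**Lemma 9.** *Let $(L,X)$ be a bridge, and let $\Omega'$ be the part of $\Omega$ on the other side of $X$ from $L$. Let $M\subset\operatorname{int}\Omega$ be a lens with long side $A$ and $\|X\|+\sigma(M)<\theta$.*

*(a) If $A\subset\operatorname{int}\Omega'$, then after peeling, $M\subset\operatorname{int}\Omega'$.*

*(b) If $A\subset X$, then after peeling, $M$ lies in $\Omega'$, fits $X$, and is glued to $L$. Their union is the lens of a bridge joining the same classes, with a shorter long curve.*

*Proof.* Put $Y=X[L]$. Extend $L$ by thin strips along $X$, on the side of $L$, to a swept band $T$ between the poles. Its sides are $X$ and a copy of $Y$. In case (b), push its side $X$ slightly inward near $A$. In both cases $T$ avoids $A$. Let $Z$ be its flip at $f$.

Collapse $M$. By Lemma 6(c), $X\approx\rho(X)$ and $Y\approx\rho(Y)$. The collapsed sweep of $T$ joins $\rho(X)$ to $\rho(Y)$, so its cost cannot be less than $\theta$. By (∗), this means that $f\notin M$ and that every strand of $Z$ in $M$ is shortest. Peel these strands.

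Let $T^-$ be the part of $T$ between $X$ and $Z$, with $Z$ pushed off $f$ toward $X$. It misses the gate of $L$, so $X$ is shortest in $T^-$. By Lemma 7, we can peel $M$ off $T^-$. This proves (a).

In case (b), $M$ now lies in $\Omega'$ together with the thin strip vacated near $A$. By (L3), it contains no piece of an edge inside that strip. Thus it leaves $A$ on the side of $\Omega'$. After peeling any crossing-free strands next to its corners, it fits $X$.

Suppose that $A$ shares no crossing with the long side of $L$. Then we can apply $M$, apply $L$ to the resulting shorter path, and undo $M$, all at cost less than $\theta$. This contradicts $X\not\approx Y$. So $L$ and $M$ are glued.

It remains to prove (L1) for $U=L\cup M$. Suppose that a shortest curve $S$ between its corners is shorter than both sides. It splits $U$ into two bands. Collapsing each band onto $S$ in turn gives routes from the two sides to $S$. Together they use each flip of the sweep once.

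Since $X[M]\approx X\not\approx Y$, the flip at $f$ cannot become cheaper. So each of its excursions across $S$ has the same length as the corresponding subarc of $S$. Reroute $S$ just beyond the outermost excursions. We obtain an equally short path lying on one side of the flip at $f$.

The two gates lie on opposite sides of that flip, so this path avoids one of them. This contradicts Lemma 8. Hence $U$ is a lens. It forms a bridge with the longer of $X[M]$ and $Y$, both of which are shorter than $X$. ∎

**Lemma 10.** *Suppose that $L,L'\subset\operatorname{int}\Omega$ both fit $X$ and contain $f$, and that both have slack at most $\theta-\|X\|$. Then $X[L]\approx X[L']$.*

*Proof.* The lenses lie on the same side of $X$. Form $T$ from $L$ as above, push it off the long side of $L'$, and collapse $L'$. The side $X$ becomes $X[L']$, and the flip at $f$ disappears. By (∗), $X[L']\approx\rho(X[L])$. Since $X[L]$ is shorter than $X$, Lemma 6(c) gives $\rho(X[L])\approx X[L]$. ∎

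**Proposition 11.** *In any disc $\Omega$, if $[\theta(X)]\le N$, then some lens in $\operatorname{int}\Omega$ of slack at most $\theta(X)-\|X\|$ fits $X$.*

*Proof.* **Step 0: threshold $-\infty$.** Homotopy classes in $\Omega\setminus V$ correspond to reduced crossing sequences. A curve with a reduced sequence is determined by it up to copying. Thus $\theta(X)=-\infty$ exactly when $X$ crosses a segment and immediately crosses back. An innermost such pair of crossings gives a bigon that fits $X$.

Otherwise put $\theta=\theta(X)$. The crossing sequence of $X$ is reduced, so $|X|\le[\theta]\le N$. Hence $\theta-\|X\|$ takes only finitely many values. We induct on this value, over all discs simultaneously.

**Step 1: a chain of classes.** By Lemma 4, there are $\approx$-classes $\mathcal A_0,\dots,\mathcal A_k$, with $k\ge1$, such that:

- $X\in\mathcal A_0$;
- $\mathcal A_k\ne\mathcal A_0$ contains a curve of length at most $\|X\|$;
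- consecutive classes are linked by a simple flip of cost $\theta$.

Take $k$ minimal. The classes are then distinct, and all curves in $\mathcal A_0,\dots,\mathcal A_{k-1}$ have length at least $\|X\|$. Therefore any bridge joining consecutive classes has a long curve of length at least $\|X\|$.

Call a curve *stable* if its threshold is at least $\theta$. A stable curve is the unique shortest curve of its class, up to copying. In particular, $X$ is stable. Call a bridge *final* if its long curve is stable.

**Step 2: every link has a final bridge.** A small disc around the vertex of the linking flip gives a bridge with an elementary lens. Suppose that a bridge $(L,X')$ for this link is not final. Then
$$\theta(X')-\|X'\|<\theta-\|X\|.$$
Induction, or Step 0, gives a lens $M$ fitting $X'$ with $\|X'\|+\sigma(M)<\theta$. Lemma 9(b) gives a bridge with a shorter long curve. This process terminates.

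**Step 3: the first bridge fits $X$.** Choose a final bridge for every link. The last one has its long curve in $\mathcal A_{k-1}$. Otherwise that curve would have length at most $\|X\|$, and applying the lens would give a shorter curve in $\mathcal A_{k-1}$.

Two consecutive bridges cannot both have their long curves in their common class $\mathcal A_i$. Those curves would be copies of each other, and Lemma 10 would give $\mathcal A_{i-1}=\mathcal A_{i+1}$.

Working backward, the first bridge has its long curve in $\mathcal A_0$. That curve is a copy of $X$. ∎

**Lemma 12 (replacement).** *Let $(L,X)$ be a bridge. Let $L'\subset\operatorname{int}\Omega$ be a lens containing $f$, with the same long side $P$ and with $\sigma(L')\le\sigma(L)$. After peeling, $(L',X)$ is a bridge joining the same classes.*

*Proof.* Every strand of $X\setminus P$ in $L'$ has both ends on the short side. Suppose that one is not shortest. Lemma 5 and Proposition 11, applied in the disc $L'$, give a lens $M\subset\operatorname{int}L'$ with long side on this strand and $\sigma(M)\le\sigma(L)$.

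The long side of each of $L,M$ avoids the other lens. Lemma 7 therefore gives $f\notin M$. By (∗), $\|X\|+\sigma(M)<\theta$. Lemma 9(b) now says that the two long sides overlap, a contradiction.

So all these strands can be peeled, and then $L'$ fits $X$. Lemma 10 gives $X[L']\approx X[L]\not\approx X$. This also forces $\|X\|+\sigma(L')=\theta$. ∎

## 5. Polynomially many keys

Let $L$ be a lens other than a bigon. By (L3), each crossing on its boundary is joined to a vertex by a segment inside $L$. We name the crossing by that half-edge. No half-edge occurs twice.

Fix a reference point on every half-edge, and model every cell of $D$ as a round disc. The *standard copy* of $L$ crosses $H$ at reference points and follows chords within cells. Thus the half-edge sequences determine the sides, and the band, up to copying.

Orient $P$ from $u$ to $v$ so that $L$ is on its left. In this section, let $f$ be the vertex of the most expensive flip of $L$.

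Call an integer $r\ge0$ *$u$-safe* if no finite union of gate-avoiding paths in $L$, each starting at $u$ and of integer length at most $r$, separates $f$ from $v$ in $L$. Define *$v$-safe* symmetrically. Safety can be tested by computing the cells and segments within distance $r$ and then testing connectivity.

If $r+r'<|P|$, then $r$ is $u$-safe or $r'$ is $v$-safe. Suppose otherwise, and take the two separating unions. They are compact and connected, and they are disjoint by (L2). A path from $f$ to $u$ meets one of them first. Continuing inside that union, it reaches that union's corner without meeting the other union. This is a contradiction.

Write $P=P_1P_2P_3$ as follows.

- $P_1$ is the longest proper prefix of the crossing sequence whose integer length is $u$-safe. It is empty if there is no such prefix.
- $P_2$ consists of the next two crossings, or the next one if only one remains.
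- $P_3$ is the rest.

If $P_3$ is nonempty, the preceding paragraph shows that $|P_3|$ is $v$-safe.

The *key* of $L$ consists of:

- the integer $h=[\operatorname{height}(L)]$;
- the first and last half-edges of $P$;
- the half-edges of $P_2$;
- the integers $|P_1|$ and $|P_3|$.

The flip nearest $P$ has a gate-avoiding push-off, so $|P|\le h$. There are therefore $O(m^4(N+1)^3)$ keys with $h\le N$.

Suppose that $L,L'$ have the same key but different long sides $P,P'$. If $P_1\ne P_1'$, follow their standard copies from the first crossing until they diverge. One of them enters the other lens. Otherwise $P_3\ne P_3'$, and the same happens backward from the last crossing. If it is $P'$ that enters $L$, we say that $L'$ *turns into* $L$.

**Lemma 13.** *If $L'$ turns into $L$, there is a lens $M$ with long side in $P'$ and $[\|P'\|+\sigma(M)]<h$.*

*Proof.* By symmetry, assume that the divergence is in $P_1$. Give both sides the same starting point $u$, just before their first crossing. Let them share a tiny arc at every common crossing.

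Follow $P'$ from $u$ until it first meets $\partial L$ or the gate of $L$ after diverging. If it meets the gate, stop just before it and continue alongside the gate to $Q$, at no cost. Call the resulting curve $\beta$. It avoids the gate. Since $P'$ rejoins $P$ by the start of $P_2$, we have $|\beta|\le|P_1|$. Thus $|\beta|$ is $u$-safe.

Let $J$ be the arc from $u$ to the end of $\beta$ along the side on which $\beta$ ends. The curves $\beta$ and $J$ cross different sequences of segments:

- If $J\subset Q$, then $J$ misses the first segment crossed by $P$, which $\beta$ crosses.
- If $J\subset P$, the sequences differ at the divergence. The curve $\beta$ cannot return to $P$ before its next crossing, because $P$ visits each cell of $L$ minus the gate at most once.

By (L1), (L2) and Lemma 3(b), $\|J\|<\|\beta\|$.

Let $R$ be the region between $\beta$ and $J$. If $R$ contains the gate, put $\Delta=L$. Otherwise let $\Delta$ be $L$ minus a sufficiently thin neighbourhood of the gate. By Lemma 5, the threshold of $\beta$ in $\Delta$ is at most $\|\beta\|+\sigma(L)$. Proposition 11 gives a lens $M\subset\Delta$ fitting $\beta$, with $\sigma(M)\le\sigma(L)$.

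We claim that $f\notin M$. If $M\subset R$, this follows from safety, because $\beta$ separates $R$ from $v$. Otherwise $M$ avoids the gate. Its boundary is then covered by the gate-avoiding paths $\beta$ and $\beta[M]$. Both start at $u$ and have integer length at most $|\beta|$, so safety again gives $f\notin M$.

Since $|P'|=|P|$, we have $[\|P'\|+\sigma(M)]\le h$. Equality would imply, by reducing modulo $n$, that $M$ has a flip at $f$. So the inequality is strict. Finally, slide the corner of $M$ off the crossing-free extension of $\beta$, if necessary. ∎

## 6. The algorithm

We build a table of lenses. Initially it contains the bigons, one for each side of each edge. For $h=0,\dots,N$, perform the following stage.

1. **Generate.** The candidates are all elementary lenses of integer height $h$, together with all lenses of integer height $h$ obtained by gluing two table lenses as in Lemma 8.
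2. **Saturate.** Consider a candidate $L$ with long side $P$. Suppose that a table lens $M$ can be glued to it with long side contained in $P$, and that $[\|P\|+\sigma(M)]<h$. Replace $L$ by the union, or discard it if the union is not a lens. Repeat as long as possible.
3. **Prune.** Simultaneously discard every candidate that turns into another candidate with the same key. The survivors with a given key all have the same long side. Add one of minimum height to the table.

**Running time.** The table has at most one entry per key, apart from the bigons. We store each lens, with its sweep and gate, as an overlay with $H$. This has polynomial size, since the sweep has at most $n$ flips, each with at most $N$ crossings.

A gluing is specified by a run of common crossings, so there are polynomially many choices for each pair of lenses. By (L3), a choice forces the order of the crossings along each edge. Whether it is realizable is then a disjointness test for vertices and chords. The same test decides whether a copy of a lens fits a given curve at a given place. Condition (L1) is a shortest-path test.

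Each saturation step preserves the height. It either adds a vertex or removes two of the at most $2m$ boundary crossings. Thus the table is built in polynomial time.

To prove completeness, we need a statement that passes to smaller discs. Call $\Omega$ *$\sigma$-convex* if every lens of slack at most $\sigma$ whose long side lies in $\operatorname{int}\Omega$ has a copy inside $\operatorname{int}\Omega$ with the same long side. The disc $D$ is $\sigma$-convex for every $\sigma$.

**Proposition 14.** *In Proposition 11, suppose that $\Omega$ is $(\theta(X)-\|X\|)$-convex. Then the lens can be chosen to be a copy of a table lens.*

*Proof.* Use the same induction. Steps 0, 1 and 3 are unchanged. We must show that every link has a final bridge whose lens is a copy of a table lens.

Fix a link. Call a lens *good* if some copy of it forms a bridge joining the two classes of this link. Recall that every such bridge $(L,X')$ has $\|X'\|\ge\|X\|$. Thus convexity applies to all lenses of slack at most $\theta-\|X'\|$.

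**Claim.** *If stage $h$ generates a good candidate, it adds a good lens to the table.*

Saturation preserves goodness. Indeed, any lens $M$ used in saturation satisfies $\|X'\|+\sigma(M)<\theta$. Convexity moves it into $\Omega$, and Lemma 9(b) applies. The resulting band is a copy of the algorithm's union, because their half-edge sequences agree.

Let $L$ be the resulting saturated good candidate, with long side $P$ and bridge $(L,X')$. Suppose that $L$ turns into another candidate. Lemma 13 gives a lens $M$ with long side in $P$ and
$$[\|P\|+\sigma(M)]<h.$$
Hence $\sigma(M)<\theta-\|X'\|\le\theta-\|X\|$. By convexity and Lemma 9(b), we may assume that $M$ fits $X'$ and lies in the disc $\Omega'$ on the other side of $X'$ from $L$.

The disc $\Omega'$ is $\sigma(M)$-convex: first use the convexity of $\Omega$, and then Lemma 9(a). Take the ends of $P$ as its poles, and push $P$ slightly into it. The lens $M$ shows that the threshold of $P$ in $\Omega'$ is at most $\|P\|+\sigma(M)$.

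By induction, a copy of a table lens of slack at most $\sigma(M)$ fits $P$ inside $\Omega'$. It lies on the side opposite $L$, since the thin strip vacated by $P$ contains no lens. It can therefore be glued to $L$ in the saturation step, a contradiction.

So $L$ survives the discarding in Step 3. The lens kept for its key has the same long side and no greater height. It contains $f$, because it has the same integer height. By convexity and Lemma 12, it is good. This proves the claim.

The elementary lens of the link is good, so the table contains a good lens. Choose one, $L$, of maximum integer height. Let $P$ be its long side and $(L,X')$ a corresponding bridge.

Suppose that this bridge is not final. Induction gives a copy $M$ of a table lens that fits $X'$, with $\|X'\|+\sigma(M)<\theta$. By Lemma 9(b), $L$ and $M$ are glued and their union is good. Since $f\notin M$, fact (∗) gives $[\sigma(M)]<[\sigma(L)]$.

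If every crossing of the long side of $M$ lies on $P$, then $M$ was in the table when $L$ was saturated, and could have been glued to it. This is impossible.

Otherwise, by Lemma 8, the union has greater integer height than both $L$ and $M$. This integer height is at most $[\theta]\le N$. So the union is generated at a later stage, and the claim contradicts the choice of $L$. The bridge is therefore final. ∎

**Proof of Theorem 1.** Build the table. Starting from $X_0$, repeatedly apply any table lens that fits the current curve. Do the same from $X_1$. Accept if both procedures end at a shortest $s$–$t$ curve.

In the first procedure, the current curve $X$ is always shortest in the region between $X_0$ and $X$. This holds initially, and it implies that a fitting lens $L$ lies ahead of $X$. Any path in the enlarged region can be collapsed into $X\cup L$, where $X[L]$ is shortest. So the property is preserved.

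Consequently, each step either sweeps new vertices or removes a bigon. Lengths decrease throughout, so there are at most $n+N$ steps. The second procedure is symmetric.

If the algorithm accepts, the two final curves are copies of each other by Lemma 3(b). Concatenating the sweeps gives a sweep of $D$ of integer height at most $N$. This is the required homotopy.

Conversely, suppose that a route of integer cost at most $N$ joins $X_0$ to $X_1$. Let $S$ be a shortest $s$–$t$ curve. Collapsing the band between $S$ and $X_1$ gives a route from $X_0$ to $S$ within the same bound. Every curve $X$ reached by the first procedure is therefore joined to $S$ within this bound.

Unless $X$ is a copy of $S$, it has $[\theta(X)]\le N$, and Proposition 14 supplies a table lens that fits it. So the first procedure reaches a copy of $S$. The same holds for the second.

Finally, the homotopy height is at most $2\sum_e w(e)$. To see this, grow a spanning forest of $H$ from $X_0$, one vertex at a time. The boundary of a thin neighbourhood of $X_0$ and the current forest crosses each edge at most twice. Trying all $K$ up to this bound proves the last assertion. ∎

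## 7. Proof of Corollary 2

**Approximation.** We use the following result of [7, §§5–6]: some optimal homotopy has a number of moves polynomial in the size of $G$, independently of the weights. It is proved there for annuli; the disc case is obtained by joining $s$ and $t$ with a very heavy edge. Thus every walk in some optimal homotopy has at most $q$ edges, for a fixed polynomial $q$.

Try every power of two $B\le4\sum_e w(e)$. Put $\delta=\epsilon B/(2q)$ and $w'(e)=\lceil w(e)/\delta\rceil$. Apply Theorem 1 to $w'$ for all $K\le2q/\epsilon+q$, and return the best homotopy found under the original weights.

When $\mathrm{OPT}\le B<2\,\mathrm{OPT}$, the rounded optimum is at most $\mathrm{OPT}/\delta+q$, which is in this range. The corresponding homotopy has original height at most $\mathrm{OPT}+\delta q\le(1+\epsilon)\mathrm{OPT}$.

**(1) Drawings.** The vertical lines through the vertices of a generic drawing form a sweep. Conversely, between consecutive flips of a sweep, the graph consists of disjoint segments. First pass those with both ends on the earlier side, and then those with both ends on the later side. Straightening the resulting family of curves gives a drawing of the same height.

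To connect the graph to $\partial D$, subdivide every edge once and give all resulting edges weight 2. Attach an edge of weight 1 from $X_0$ to an outer angle, trying every angle. In an optimal drawing, the leftmost point may be taken to be a vertex, and the new edge can run horizontally to the left. The best weighted height is therefore $2\,\mathrm{OPT}$ or $2\,\mathrm{OPT}+1$. Deleting the new edge gives an optimal drawing.

**(2) Grid-major height.** Represent the vertices of the graph $\Gamma$ by discs with disjoint interiors, touching once for each edge. Their boundaries form the medial graph. We claim that $\Gamma$ is a minor of a grid with $k$ rows exactly when some such representation meets every generic vertical line in at most $k$ intervals. The argument follows the contact-representation idea of [2].

Given a minor model, thicken spanning trees of its branch sets so that they touch at the midpoints of the grid edges representing edges of $\Gamma$. Every interval on a vertical line then meets a grid row, so there are at most $k$ intervals.

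Conversely, sweep a representation from left to right. Maintain a grid column in which the current intervals occupy distinct rows, in order. Extra columns allow intervals to shift into free rows, appear, disappear, split or merge. At a contact, either the two intervals are neighbours just before or just after it, or one replaces the other. Use adjacent rows in the first case and the same row in the second. At most $k$ rows are needed.

A 3-connected planar graph has a unique embedding up to reflection and the choice of outer face. Its grid-major height is therefore half the minimum drawing height of its medial graph, minimized over the outer faces of $\Gamma$. Apply (1).

**(3) Ropes.** The problem in [3] is to sweep a plane acyclic digraph, with unique source $s$ and sink $t$, by directed $s$–$t$ paths with as few edges as possible. Let $\varphi$ be a topological numbering and $\Lambda$ the number of edges. Give the edge $ab$ the weight $1+\Lambda(\varphi(b)-\varphi(a))$, and put $C=\Lambda(\varphi(t)-\varphi(s))$.

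A directed path with $r$ edges has weight $C+r\le C+\Lambda$. Any walk using an edge backward has weight at least $C+2\Lambda$. A sweep by directed paths exists, so every optimal homotopy uses only directed paths. The homotopy from Theorem 1 flips each face once and is therefore an optimal rope sweep. ∎
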